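\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{lemme}{Lemma}
\newtheorem*{prop}{Proposition}
\newcommand{\cucu}{\hfill $\Box$}
\newcommand{\HH}{{\rm H}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Nori's connectivity theorem outside a small base locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

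\begin{abstract}
Let $\X\subset Y\times T$ be a family of $N$-dimensional complete
intersections of degrees at least $d\gg0$ in a smooth complex projective
variety $Y$, of codimension $c$ in the space of all of them. I show that
Nori's connectivity theorem holds in its whole range once a closed subset
is removed, whose fibres are base loci of linear systems of degree
proportional to $d$ and of codimension $O(c)$. For hypersurfaces this subset
is proper until $c$ reaches a positive proportion of
$\dim\HH^0(Y,\OO(d))$. I deduce the Hodge conjecture on $\X$ in every
codimension $q<N$, modulo classes from $Y\times T$, for
$c\leq\varepsilon d^{N-q+2}$. I also settle Otwinowska's algebraicity
conjecture. It is true in even degree, in a larger range than predicted.
It is false in odd degree, and I determine the obstruction.
\end{abstract}

\maketitle
\addtocounter{section}{-1}

\section{Introduction}

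\subsection{Nori's theorem in positive codimension}
Let $Y$ be a smooth connected complex projective variety of dimension
$n=N+r$, with $N,r\geq1$. Fix a very ample sheaf $\OO(1)$ and write
$S^l=\HH^0(Y,\OO(l))$. Let $d_1,\dots,d_r$ be positive integers and let
$d$ be the smallest one. A \emph{family} is a morphism
$$\phi\colon T\to\PP S^{d_1}\times\dots\times\PP S^{d_r}$$
from a smooth connected variety. It defines $r$ hypersurfaces in
$\Y_T=Y\times T$, whose intersection is denoted by $\X_T$. The family has
\emph{codimension at most $c$} if $\dim\coker d\phi(t)\leq c$ for all
$t\in T$. Cohomology and Chow groups have rational coefficients, extended
to $\C$ when the Hodge filtration $F$ is applied. The \emph{vanishing
cohomology} is
$$\HH^k(\X_T)_v=\coker\bigl(\HH^k(\Y_T)\to\HH^k(\X_T)\bigr)
\subset\HH^{k+1}(\Y_T,\X_T).$$

For $c=0$ and $d\gg0$, Nori \cite{nori} proved that
$\HH^{k+1}(\Y_T,\X_T)=0$ for $k<2N$. Effective forms are given in
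\cite{Pa,Na,Vo}. For hypersurfaces, Otwinowska \cite{O1} showed that the
vanishing for $k=2q$ and $k=2q+1$ persists as long as $c$ stays
asymptotically below $d^{N-q}/(N-q)!$. For $q\geq N/2$ this threshold is
attained by hypersurfaces containing a linear space. She conjectured that
the classes which appear just beyond it come from algebraic cycles and
higher Chow cycles. The evidence was her theorem \cite{O2} on the middle
degree $k=N$, which covers $c\leq b\,d^{N-q}/(N-q)!$ with $b$ at most a
small power of $d$.

This paper describes the cohomology beyond the threshold in all degrees
$k<2N$.

\subsection{Connectivity outside a base locus}
The main result needs no smoothness assumption on $\X_T$ or on its fibres.

\begin{theo}\label{main}
Let $p_0\geq N$. There are constants $\eta\in\,]0,1[$, $C$ and $D$,
depending only on $Y$, $\OO(1)$, $r$ and $p_0$, with the following
property. Let $d\geq D$ and $e=[\eta d]$. For every family of codimension
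at most $c$ there is, after replacing $T$ by a dense open subset, a
subbundle $\cI\subset S^e\otimes\OO_T$ of corank at most $Cc$ whose base
locus $B\subset\Y_T$ satisfies:
\begin{enumerate}
\item[(i)] the scheme $\X_T\setminus B$ is smooth of pure codimension $r$;
\item[(ii)] $F^p\HH^{p+q+1}(\Y_T\setminus B,\X_T\setminus B)=0$ for
$0\leq p\leq p_0$ and $q<N$;
\item[(iii)] $\HH^{k+1}(\Y_T\setminus B,\X_T\setminus B)=0$ for $k<2N$.
\end{enumerate}
These assertions remain true if $T$ is shrunk further, and if $B$ is
replaced by $A\cup B$, where $A$ is the common zero locus of any set of
sections of $S^e\otimes\OO_T$.
\end{theo}

Thus, over the open subset of the theorem, the whole failure of
connectivity is cohomology with supports in $B$:
\begin{equation}\label{iso}
\HH^{k+1}_B(\Y_T,\X_T)\stackrel{\sim}{\longrightarrow}\HH^{k+1}(\Y_T,\X_T)
\qquad(k<2N).
\end{equation}
For $c=0$ the set $B$ is empty. In general there is a constant
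$\varepsilon>0$ such that the fibres $B_t$ have dimension at most $m$
whenever $c\leq\varepsilon d^{m+1}$ (section~\ref{size}).

Connectivity theorems for open varieties were obtained by Asakura and
Saito \cite{AS}, Bouali \cite{Bo} and Aguilar \cite{Ag}, for a boundary
with normal crossings which is transversal to the members of the family.
Here the singularities of $B$ and its position with respect to $\X_T$ are
not under control. In the main examples $B$ has components contained
in~$\X_T$.

\subsection{Algebraic classes}
In the rest of the introduction, $\X_T$ is smooth of pure codimension $r$.
Singular fibres are allowed, and $T$ is \emph{not} shrunk unless this is
stated. I assume $d\geq D$. The constants $D$ and $\varepsilon>0$ depend
only on $Y$, $\OO(1)$ and $r$. The weight filtration is denoted by $W$,
and a \emph{Hodge class} of type $(j,j)$ is an element in the image of a
morphism from $\QQ(-j)$.

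\begin{theo}\label{coniveau}
Let $1\leq s\leq N$. Assume either $c\leq\varepsilon d^{N-s+1}$, or
$2s\leq N+1$ and $c\leq\varepsilon d^{N-s+2}$. Then for $k<2N$ every class
in $W_k\HH^k(\X_T)$ is the sum of the restriction of a class in
$W_k\HH^k(\Y_T)$ and of a class supported in codimension at least $s$.
\end{theo}

\begin{cor}
Let $2\leq q<N$. Assume either $c\leq\varepsilon d^{N-q+2}$, or
$2q\leq N+3$ and $c\leq\varepsilon d^{N-q+3}$. Then every Hodge class of
type $(q,q)$ in $\HH^{2q}(\X_T)$ is the sum of the class of an algebraic
cycle and of the restriction of a Hodge class of $\Y_T$.
\end{cor}

For $Y=\PP^n$ the Hodge conjecture in codimension $q$ on $\X_T$ is thereby
reduced to the Hodge conjecture on $T$. For hypersurfaces and $q=2$, the
permitted codimension is a positive proportion of $\dim S^d$.

\subsection{The algebraicity conjecture}
Now let $r=1$, $1\leq q<N$ and $m=N-q$. The topological form of
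Otwinowska's conjecture is the following.

\begin{conj}[{\cite[Conjecture 2]{O1}}]
Fix an integer $b\geq1$. If $d$ is large and $c\leq b\,d^m/m!$, then
$\HH^{2q}(\X_T,\C)_v$ is spanned by classes of algebraic cycles, and
$\HH^{2q+1}(\X_T,\C)_v$ is spanned by the regulators of
$\CH^{q+1}(\X_T,1)$ and their complex conjugates.
\end{conj}

\subsubsection{Even degree}
The first half is true, and $b$ may grow linearly with $d$.

\begin{theo}\label{even}
Assume $c\leq\varepsilon d^{m+1}$. There are irreducible subvarieties
$Z_1,\dots,Z_h\subset\X_T$ of codimension $q$, dominating $T$, whose
classes form a basis of
$$\HH^{2q}(\X_T)_v=\HH^{2q+1}(\Y_T,\X_T).$$
If $c\leq b\,d^m/m!$ and $d$ is large in terms of $b$, $Y$ and $\OO(1)$,
then the general fibre of $Z_1\cup\dots\cup Z_h\to T$ has degree at most
$b$.
\end{theo}

\subsubsection{Odd degree}
Let $\widetilde Z_i$ be a smooth projective model of $Z_i$.

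\begin{theo}\label{odd}
Assume $c\leq\varepsilon d^{m+1}$.
\begin{enumerate}
\item[(i)] There is an exact sequence of mixed Hodge structures, for some
$u\geq0$,
$$0\to\bigoplus_{i=1}^h\HH^1(\widetilde Z_i)(-q)\to\HH^{2q+1}(\X_T)_v
\to\QQ(-q-1)^{u}\to0.$$
\item[(ii)] If $Y=\PP^{N+1}$, every Hodge class in $\HH^{2q+1}(\X_T)_v$
becomes, after shrinking $T$, the regulator of an element of
$\CH^{q+1}(\X_T,1)$.
\item[(iii)] Let $Y=\PP^{N+1}$ and $q\geq N/2$. Let $V\subset Y$ be a
smooth connected subvariety of dimension $m$ with $\HH^1(V)\neq0$, and let
$T$ be the space of smooth hypersurfaces of degree $d\gg0$ containing $V$.
Then $c\sim(\deg V)\,d^m/m!$, and regulators and their conjugates do not
span $\HH^{2q+1}(\X_T,\C)_v$.
\end{enumerate}
\end{theo}

Varieties $V$ as in (iii) exist, since every smooth projective $m$-fold
embeds in $\PP^{2m+1}\subset\PP^{N+1}$. So the second half of the
conjecture fails in each odd degree $k$ with $N<k<2N$, even over an open
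subset of a linear system. The Hodge-theoretic form
\cite[Conjecture~1]{O1} fails with it. By (i) and (ii), for $Y=\PP^{N+1}$
the second half holds over the generic point of $T$ if and only if all the
$\HH^1(\widetilde Z_i)$ vanish. Assertion (ii) is a case of Beilinson's
Hodge conjecture, which is false for general open varieties \cite{Ja,JL}.

\subsection{Summary}
For hypersurfaces, and with $m=N-q$, the picture is as follows.
\begin{trivlist}
\item\ \ a: for $c$ asymptotically below $d^m/m!$ there is no vanishing
cohomology in degrees $2q$ and $2q+1$, by \cite{O1}.
\item\ \ b: for $c\leq\varepsilon d^{m+1}$ this cohomology is described by
Theorems~\ref{even} and~\ref{odd}.
\item\ \ c: for $c\leq\varepsilon d^{m+2}$ its Hodge classes of type
$(q,q)$ are algebraic, by the Corollary.
\item\ \ d: for $c\leq\varepsilon d^{N+1}$ Nori's theorem holds outside a
proper closed subset, by Theorem~\ref{main}.
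\end{trivlist}

The proof starts from a space $U$ of sections of degree $d-e$ whose
syzygies have small degree and whose dimension is \emph{independent
of $d$}. Asking that $PU$ be tangent to the family imposes only $O(c)$
linear conditions on $P\in S^e$, and this defines $\cI$. Dividing the
corresponding vector fields by $P$ gives a bundle of logarithmic vector
fields which is almost as positive as for a dominant family. The poles
created in this way have bounded order, so they are harmless when $e/d$ is
small.

The passage from coherent vanishing to topology is Nori's, and the use of
kernel bundles goes back to Green \cite{Gr}. The idea of finding the cycles
in the base locus of low degree equations attached to the tangent space is
in \cite{O2}. The bound on poles (Lemma~\ref{pole}) is a variant for pairs
of the theorem of Deligne and Dimca \cite{DD}.

\section{Proof of Theorem~\ref{main}}

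\subsection{Reduction to a principal open set}
A vector bundle $\cF$ on $Y$ is called \emph{$\rho$-acyclic} if
$\HH^j(Y,\cF(l))=0$ for all $j>0$ and $l\geq\rho$. This property passes to
extensions, to direct summands, to positive twists, and to bundles with a
finite left resolution by $\rho$-acyclic bundles. For a base point free
subspace $U\subset S^a$, let $\cK_U$ be the kernel of
$U\otimes\OO_Y\to\OO(a)$.

\begin{lemme}\label{small}
Let $a\geq\kappa\geq1$ be integers. There is a base point free subspace
$U\subset S^a$ with $\dim U\leq(n+1)^\kappa$ such that $\cF\otimes\cK_U$ is
$(\rho+n\lceil a/\kappa\rceil)$-acyclic whenever $\cF$ is $\rho$-acyclic.
\end{lemme}

The lemmas of this section are proved in section~\ref{proofs}. Put
$$i_0=p_0+n,\qquad\kappa=4ni_0,\qquad a_{-1}=0,\quad a_i=a_{i-1}+i+r+1,
\qquad\eta=\frac1{8i_0a_{i_0}}.$$
Take $d$ so large that $e\geq1$ and $d-e\geq\kappa$. Choose
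$U_\nu\subset S^{d_\nu-e}$ by Lemma~\ref{small} and let
$U=\bigoplus_\nu U_\nu$. Then $\dim U\leq C:=r(n+1)^\kappa$.

After shrinking $T$, the map $\phi$ is given by sections
$f_\nu\in S^{d_\nu}\otimes\OO(T)$. Consider
$$w\colon T_T\oplus\OO_T^r\to\bigoplus_\nu S^{d_\nu}\otimes\OO_T,\qquad
(v,g)\mapsto(vf_\nu+g_\nu f_\nu)_\nu .$$
Its cokernel at $t$ is $\coker d\phi(t)$. Call $P\in S^e\otimes\OO(T)$
\emph{admissible} if $P_t\neq0$ for all $t$ and if the multiplication map
$P\colon U\otimes\OO_T\to\bigoplus S^{d_\nu}\otimes\OO_T$ factors through
$w$. For a nonempty set $J\subset\{1,\dots,r\}$ let
$\Delta_J=\sum_{\nu\in J}\dv f_\nu$.

\begin{prop}
There is an integer $D$, depending only on $Y$, $\OO(1)$, $r$ and $p_0$,
such that the following holds for $d\geq D$. Let $P$ be admissible, let $Q$
be a nonzero multiple of $P$ of degree at most $2i_0e$ along $Y$, and let
$M^\circ=\{Q\neq0\}\subset\Y_T$. Then the divisors $\dv f_\nu$ are smooth
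and transversal on $M^\circ$, and for all $J$
$$F^p\HH^l(M^\circ,\Delta_J\cap M^\circ)=0\qquad(0\leq p\leq p_0,\ l<p+n).$$
\end{prop}

This implies Theorem~\ref{main}. Shrink $T$ so that it is affine, $w$ has
constant rank, and the map induced by multiplication
$$S^e\otimes\OO_T\to U^\vee\otimes\coker w$$
has constant rank and free kernel $\cI$. The corank of $\cI$ is at most
$Cc$. Since $T$ is affine, the members $P_i$ of a basis of $\cI$ are
admissible, and they stay so on every open subset of $T$. Let $R_j$ be
finitely many equations of degree $e$ for $A$; for $A=\emptyset$ take a
basis of $S^e$. The sets $\{P_iR_j\neq0\}$ cover
$\Y_T\setminus(A\cup B)$, which gives (i). The Proposition applies to any
nonempty intersection $M^\circ$ of at most $i_0$ of them.

Let $l\leq p+N$. The set $M^\circ\setminus\X_T$ is covered by the open sets
$\{f_\nu\neq0\}$. The associated left resolution of the constant sheaf,
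extended by zero to $M^\circ$, exhibits the mixed Hodge structure
$\HH^l(M^\circ,\X_T\cap M^\circ)$ as an iterated extension of subquotients
of the $\HH^{l+|J|-1}(M^\circ,\Delta_J\cap M^\circ)$. As
$l+|J|-1<p+n$ and $F^p$ is an exact functor,
$$F^p\HH^l(M^\circ,\X_T\cap M^\circ)=0.$$
In total degree $l$, the Mayer--Vietoris spectral sequence of the covering
$\{P_iR_j\neq0\}$ only involves intersections of at most $l+1\leq i_0$
sets. This proves (ii).

By (i), the group in (iii) has weights at least $k$. If it were nonzero,
Hodge symmetry would give $F^p\neq0$ for $p=\lceil k/2\rceil\leq N$. This
contradicts (ii) with $q=[k/2]<N$.\cucu

\subsection{Proof of the Proposition}
Fix $J$; the index $\nu$ now runs through $J$. Write $M=\Y_T$,
$\mu=\dim M$, $\Delta=\Delta_J$ and $\Theta=\dv Q$. Let $\omega_M$ be the
canonical sheaf and let $\partial$ be the exterior derivative of
meromorphic forms. Let $\cL^\bullet$ be the $\OO_M$-algebra of meromorphic
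forms generated by $\Omega^1_M$ and by the $\partial f_\nu/f_\nu$, computed
in local trivialisations. It is stable under $\partial$, and for every
integer $a$
\begin{equation}\label{leibniz}
\partial\bigl(\cL^\bullet(-(a+1)\Theta)\bigr)\subset\cL^\bullet(-a\Theta).
\end{equation}

Two more lemmas are needed. The first one extends the logarithmic tangent
bundle of $M^\circ$ across $\Theta$.

\begin{lemme}\label{lattice}
The divisors $\dv f_\nu$ are smooth and transversal on $M^\circ$. There is
a locally free subsheaf $\cN\subset T_M(\Theta)$, equal to
$T_M(-\log\Delta)$ on $M^\circ$, such that:
\begin{enumerate}
\item[(a)] the restriction $\cN_t$ of $\cN$ to any $Y\times\{t\}$ is an
iterated extension of bundles $\cK_{U_\nu}(e)$, $\OO_Y$ and $T_Y$;
\item[(b)] if $\bigwedge^i\cN\otimes\omega_M(\Delta)$ is viewed by
contraction as a sheaf of meromorphic forms, then
$$\textstyle\cL^{\mu-i}\subset\bigwedge^i\cN\otimes\omega_M(\Delta)\subset
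\cL^{\mu-i}\bigl((i+r)\Theta\bigr).$$
\end{enumerate}
\end{lemme}

The second one shows that such an extension bounds the Hodge filtration,
whatever the singularities along $\Theta$ are.

\begin{lemme}\label{pole}
Let $\cE^\bullet\subset\cL^\bullet(-\Theta)$ be a subcomplex of locally
free $\OO_M$-modules which equals $\Omega^\bullet_M(\log\Delta)$ on
$M^\circ$. Put $\cC^i=(\cE^{\mu-i})^\vee\otimes\omega_M$. If
$\HH^{l-i}(M^{\rm an},\cC^i)=0$ for all $i\geq p$, then
$F^p\HH^l(M^\circ,\Delta\cap M^\circ)=0$.
\end{lemme}

Granting the lemmas, define
$$\textstyle\cE^{\mu-i}=\bigwedge^i\cN\otimes\omega_M(\Delta-a_i\Theta),
\qquad\text{so that}\qquad
\cC^i=\bigwedge^i\cN^\vee\otimes\OO_M(a_i\Theta-\Delta).$$
By Lemma~\ref{lattice}(b) and the definition of the $a_i$,
$$\cL^{\mu-i}(-a_i\Theta)\subset\cE^{\mu-i}\subset
\cL^{\mu-i}\bigl(-(a_{i-1}+1)\Theta\bigr).$$
With (\ref{leibniz}), this shows that $\cE^\bullet$ is a subcomplex of
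$\cL^\bullet(-\Theta)$. By Lemma~\ref{pole} it is enough to prove
$\HH^j(M^{\rm an},\cC^i)=0$ for $j<n$ and $i\leq i_0$. By base change and
the Leray spectral sequence for $M\to T$, it is enough to prove the same
vanishing on each $Y\times\{t\}$. By Serre duality this amounts to the
vanishing of the higher cohomology of
\begin{equation}\label{twist}
\textstyle\omega_Y\otimes\bigwedge^i\cN_t\otimes
\OO\bigl(\sum_{\nu\in J}d_\nu-a_i\deg Q\bigr).
\end{equation}

Choose $\rho\geq0$ such that $\omega_Y\otimes T_Y^{\otimes i}$ is
$\rho$-acyclic for $0\leq i\leq i_0$, and let $d'=\max_{\nu\in J}d_\nu$.
By Lemmas~\ref{small} and~\ref{lattice}(a), the bundle
$\omega_Y\otimes\cN_t^{\otimes i}$ is $\rho'$-acyclic, where
$$\rho'=\rho+i_0n\lceil d'/\kappa\rceil\leq\rho+i_0n+d'/4.$$
So is its direct summand $\omega_Y\otimes\bigwedge^i\cN_t$. The twist in
(\ref{twist}) is at least $d'-2i_0a_{i_0}e\geq3d'/4$. This is at least
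$\rho'$ as soon as $d\geq2(\rho+i_0n)$.\cucu

\subsection{Proof of the Lemmas}\label{proofs}

\subsubsection{Proof of Lemma~\ref{small}}
Choose $x_0,\dots,x_n\in S^1$ without common zero and let
$V_b=\langle x_0^b,\dots,x_n^b\rangle$. The Koszul complex is a left
resolution of $\cK_{V_b}$ by sums of sheaves $\OO(-jb)$ with
$1\leq j\leq n$. Hence $\cF\otimes\cK_{V_b}$ is $(\rho+nb)$-acyclic.

Write $a=b_1+\dots+b_\kappa$ with $1\leq b_j\leq\lceil a/\kappa\rceil$, and
let $U$ be the image in $S^a$ of
$\widetilde U=V_{b_1}\otimes\dots\otimes V_{b_\kappa}$. Evaluating one
factor at a time filters the kernel of the surjection
$\widetilde U\otimes\OO_Y\to\OO(a)$. The $j$-th quotient is a sum of copies
of $\cK_{V_{b_j}}(b_1+\dots+b_{j-1})$. The bundle $\cK_U$ is a direct
summand of this kernel, and the lemma follows.\cucu

\subsubsection{Proof of Lemma~\ref{lattice}}
Let $\cG$ be the vector bundle on $M$ of tuples $(\xi,(\delta_\nu))$, where
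$\xi$ is a vector field and $\delta_\nu$ is a differential operator of
order at most one on $\OO(d_\nu)$ with symbol $\xi$. Let
$$\sigma\colon\cG\to\bigoplus_\nu\OO(d_\nu),\qquad
(\xi,(\delta_\nu))\mapsto(\delta_\nu f_\nu).$$
In local trivialisations, $\cG=T_M\oplus\OO_M^J$ and
$\sigma(\xi,g)=(\xi f_\nu+g_\nu f_\nu)$. The bundle $\cG$ contains the
pull-back of $T_T\oplus\OO_T^J$, and the quotient is the pull-back of
$T_Y$.

Put $U_J=\bigoplus_{\nu\in J}U_\nu$. Admissibility gives a map
$U_J\otimes\OO_T\to T_T\oplus\OO_T^J$, which is injective on each fibre
because $P_t\neq0$. It makes $U_J\otimes\OO_M$ a subbundle of $\cG$ on
which $\sigma$ is $P$ times the evaluation map. In particular $\sigma$ is
onto where $P\neq0$. At such a point the differentials of those $f_\nu$
which vanish are therefore independent. This is the first assertion.

Now allow this subbundle a pole along $P=0$:
$$\cG'=\cG+U_J\otimes\OO_M(\dv P)\ \subset\ \cG(\dv P).$$
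This sheaf is an extension of $\cG/(U_J\otimes\OO_M)$ by
$U_J\otimes\OO_M(\dv P)\simeq U_J\otimes\OO(e)$, so it is locally free. The
map $\sigma$ extends to $\cG'$. On $U_J\otimes\OO(e)$ it is the evaluation
map, which is onto everywhere. Its kernel $\cN$ is therefore a subbundle of
$\cG'$, and there is an exact sequence
$$0\to\bigoplus_\nu\cK_{U_\nu}(e)\to\cN\to\cG/(U_J\otimes\OO_M)\to0.$$
This gives (a). On $\cN$ one has $g_\nu=-\xi f_\nu/f_\nu$. Hence
$(\xi,g)\mapsto\xi$ embeds $\cN$ in $T_M(\Theta)$, with image
$T_M(-\log\Delta)$ on $M^\circ$.

Assertion (b) is local. A linear form on $\cN$ extends to $\cG'\supset\cG$,
so it can be written $\theta(\xi)+\sum h_\nu g_\nu$ with $\theta$ and the
$h_\nu$ regular. It is thus the form
$\theta-\sum h_\nu\,\partial f_\nu/f_\nu$, and $\cN^\vee\subset\cL^1$.
Consequently
$$\textstyle\bigwedge^i\cN^\vee\wedge\cL^{\mu-i}\subset\cL^\mu\subset
\omega_M(\Delta),$$
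which is the first inclusion.

For the second one, fix $\nu$. An element of $U_\nu$ which does not vanish
at the point considered gives a local section $(\xi,g)$ of $\cG$ with
$$\xi f_\nu+g_\nu f_\nu=P,\qquad
\xi f_{\nu'}+g_{\nu'}f_{\nu'}=0\quad(\nu'\neq\nu).$$
The contraction $\iota_\xi$ preserves the algebra generated by $\Omega^1_M$
and any set of forms $\partial f_{\nu'}/f_{\nu'}$ with $\nu'\neq\nu$. For a
meromorphic form $\beta$ of top degree,
$$\frac{P\beta}{f_\nu}=g_\nu\beta+
\frac{\partial f_\nu}{f_\nu}\wedge\iota_\xi\beta .$$
Starting from a regular form and treating the indices one at a time, one
finds $P^{|J|}\omega_M(\Delta)\subset\cL^\mu$. Finally
$P\cN\subset\cG\cap\ker\sigma$, so contraction with a section of $P\cN$
preserves $\cL^\bullet$. Hence
$P^{i+r}\bigwedge^i\cN\otimes\omega_M(\Delta)\subset\cL^{\mu-i}$.\cucu

\subsubsection{Proof of Lemma~\ref{pole}}
Compactify $M$ and resolve singularities without changing $M^\circ$. One
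obtains a smooth compactification $\overline M$ of $M^\circ$ in which the
boundary and the closure $\overline\Delta$ of $\Delta\cap M^\circ$ form a
divisor $\Gamma$ with simple normal crossings. It contains an open set
$\widetilde M$ with a proper map $\tau\colon\widetilde M\to M$ which is the
identity over $M^\circ$. Let
$\widetilde\Theta=\widetilde M\setminus M^\circ$. On $\widetilde M$ put
$$\widetilde\cE^\bullet=\Omega^\bullet(\log\Gamma)(-\widetilde\Theta),
\qquad
\widetilde\cC^\bullet=\Omega^\bullet(\log\Gamma)(-\overline\Delta).$$
Then $\widetilde\cC^i=(\widetilde\cE^{\mu-i})^\vee\otimes
\omega_{\widetilde M}$. The space $F^p\HH^l(M^\circ,\Delta\cap M^\circ)$ is
the image of the hypercohomology of
$\Omega^{\geq p}(\log\Gamma)(-\overline\Delta)$ on $\overline M$; this
follows from \cite{De} on resolving that complex by the logarithmic
complexes of $\overline M$ and of the strata of $\overline\Delta$. So it
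lies in the image of
\begin{equation}\label{res}
{\mathbb H}^l(\widetilde M^{\rm an},\widetilde\cC^{\geq p})\to
{\mathbb H}^l((M^\circ)^{\rm an},\widetilde\cC^\bullet)
=\HH^l(M^\circ,\Delta\cap M^\circ;\C).
\end{equation}
I show that this map is zero.

Let $\Phi^{a,b}$ be the space of compactly supported $C^\infty$ forms of
type $(0,b)$ on $M$ with values in $\cE^a$. Outside $\Theta\cup\Delta$ they
are ordinary forms of type $(a,b)$. The complex $\cE^\bullet$ is stable
under $\partial$, hence by the Leibniz rule under multiplication by
$\Omega^1_M$. So $\partial$ and $\bar\partial$ act on
$\Phi^{\bullet,\bullet}$ as differential operators with $C^\infty$
coefficients.

Let $\Psi^{i,j}$ be the topological dual of $\Phi^{\mu-i,\mu-j}$. It is the
space of currents of type $(0,j)$ with values in $\cC^i$. The transposed
operators make $\Psi^{\bullet,\bullet}$ a double complex whose $i$-th
column computes $\HH^\bullet(M^{\rm an},\cC^i)$. By hypothesis, the total
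complex of $\Psi^{\geq p,\bullet}$ has no cohomology in degree $l$. The
same construction applied to $\widetilde\cE^\bullet$ gives
$\widetilde\Phi$ and $\widetilde\Psi$, and
$\widetilde\Psi^{\geq p,\bullet}$ computes the source of (\ref{res}).

The pull-back of $\cL^\bullet$ has logarithmic poles along $\Gamma$, and
$\tau^*\Theta\geq\widetilde\Theta$. Hence $\cE^\bullet$ pulls back into
$\widetilde\cE^\bullet$. As $\tau$ is proper, this gives a continuous map
of double complexes $\Phi\to\widetilde\Phi$. Its transpose
$\widetilde\Psi\to\Psi$ preserves bidegrees and commutes with the
restriction of currents to $M^\circ$. Therefore (\ref{res}) factors through
$\HH^l(\Psi^{\geq p,\bullet})=0$.\cucu

\section{Proof of Theorem~\ref{coniveau} and of its Corollary}

From now on $p_0=N$, and $\X_T$ is smooth of pure codimension $r$.

\subsection{The size of the base locus}\label{size}
Let $V\subset Y$ be reduced, of pure dimension $m$ and degree $\delta$, and
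let $h_V(l)$ be the rank of $S^l\to\HH^0(V,\OO(l))$. A general choice of
$m+2$ elements of $S^1$ maps $V$ onto a hypersurface of degree $\delta$ in
$\PP^{m+1}$. Hence
\begin{equation}\label{hilb}
h_V(l)\geq\sum_{j=0}^{\min(\delta-1,l)}\binom{l-j+m}{m}.
\end{equation}
This is at least $l^m/m!$, and it is at least $l^{m+1}/(m+1)!$ if
$\delta>l$. On the other hand $h_V(e)\leq Cc$ when $V\subset B_t$.

Fix $\varepsilon>0$ with $2C\varepsilon<(\eta/2)^{n+1}/(n+1)!$. Increase
$D$ so that $e\geq\eta d/2$ and $\varepsilon d\geq n$. For $0\leq m\leq N$
one obtains:

\smallskip\noindent
$(*)$ \emph{For a family of codimension at most $2\varepsilon d^{m+1}$, the
fibres $B_t$ have dimension at most $m$, and their components of dimension
$m$ have degree at most $e$.}

\subsection{Stratification of the base}\label{strata}
By noetherian induction, $T$ is a finite disjoint union of smooth connected
subvarieties $T_0,T_1,\dots$ such that each $T_0\cup\dots\cup T_\alpha$ is
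open and Theorem~\ref{main} holds over the whole of each $T_\alpha$. The
open stratum $T_0$ may be taken as small as desired. In particular I assume
that the fibres over $T_0$ are smooth of dimension $N$.

Fix $\alpha$ and let $j$ be the codimension of $T_\alpha$ in $T$. The family
over $T_\alpha$ has codimension at most $c+j$. Write $\Y_\alpha$,
$\X_\alpha$, $B_\alpha$ for the objects over $T_\alpha$, and $\Y'$, $\X'$
for those over $T_0\cup\dots\cup T_\alpha$. If $j>n$, both
$\Y_\alpha\subset\Y'$ and $\X_\alpha\subset\X'$ have codimension greater
than $N$. Such strata support no cohomology of degree at most $2N$ and will
be ignored. If $j\leq n$ and $c\leq\varepsilon d^{m+1}$, then $(*)$ applies
to $B_\alpha$.

By Theorem~\ref{main}(i), $\Y_\alpha$ meets $\X'$ transversally outside
$B_\alpha$. The Thom isomorphisms and Theorem~\ref{main}(iii) give
\begin{equation}\label{thom}
\HH^l_{\Y_\alpha\setminus B_\alpha}
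(\Y'\setminus B_\alpha,\X'\setminus B_\alpha)=0\qquad(l\leq2N).
\end{equation}

\subsection{Proof of Theorem~\ref{coniveau}}
For $Z$ closed in a smooth variety $M$, the group $\HH^k_Z(M)$ has weights
at least $k$ (\cite{De}, \cite[\S6]{Ja}). By the localisation sequence, for
every open set $M'\subset M$ the map
\begin{equation}\label{extend}
W_k\HH^k_Z(M)\to W_k\HH^k_{Z\cap M'}(M')
\end{equation}
is onto. Recall also that $W_k$ is an exact functor.

I prove the theorem for $\X'$ by induction on $\alpha$. Let
$\lambda\in W_k\HH^k(\X')$. Its restriction to $\X'\setminus\X_\alpha$ has a
decomposition of the required kind, and both terms extend by
(\ref{extend}). After subtracting the extensions, $\lambda$ comes from a
class $\lambda'\in W_k\HH^k_{\X_\alpha}(\X')$. By (\ref{thom}), outside
$B_\alpha$ the class $\lambda'$ is the restriction of an element of
$W_k\HH^k_{\Y_\alpha\setminus B_\alpha}(\Y'\setminus B_\alpha)$. This element
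extends to $W_k\HH^k_{\Y_\alpha}(\Y')$ by (\ref{extend}). After a second
subtraction, $\lambda$ is supported on $B_\alpha\cap\X_\alpha$. It remains to
check that this set has codimension at least $s$ in $\X'$.

If $c\leq\varepsilon d^{N-s+1}$, this follows from $(*)$ with $m=N-s$.
In the other case $(*)$ applies with $m=N-s+1$ and gives codimension at
least $s-1+j$, which is enough for $j\geq1$. For $j=0$, suppose that a
fibre $X_t$ contains an $m$-dimensional component $V$ of $B_t$. The
codimension of $V$ in $X_t$ is $s-1<N/2$. By the Lefschetz hyperplane
theorem its class is the restriction of an integral class of $Y$. Its
degree is then a positive multiple of $d_1\cdots d_r$, whereas
$\deg V\leq e<d$ by $(*)$. This is a contradiction.\cucu

\subsection{Proof of the Corollary}
Apply Theorem~\ref{coniveau} with $k=2q$ and $s=q-1$. One closed set $Z$ of
pure codimension $q-1$ serves as a support for all classes. Let
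$\widetilde Z$ be a projective resolution of a compactification of $Z$. Then
$\HH^2(\widetilde Z)(1-q)$ maps onto $W_{2q}\HH^{2q}_Z(\X_T)$
(\cite[\S7]{Ja}). So
$$W_{2q}\HH^{2q}(\Y_T)\oplus\HH^2(\widetilde Z)(1-q)\to W_{2q}\HH^{2q}(\X_T)$$
is a surjection of polarisable pure Hodge structures, and Hodge classes
lift along it. The Hodge classes of $\HH^2(\widetilde Z)$ are algebraic by
the Lefschetz theorem on $(1,1)$-classes.\cucu

\section{Proof of Theorem~\ref{even}}

Here $r=1$, $m=N-q$ and $c\leq\varepsilon d^{m+1}$.

\subsection{Restriction to the open stratum}
Use the notation of section~\ref{strata}, with $1\leq j\leq n$. By $(*)$,
the set $B_\alpha$ has codimension at least $q+2$ in $\Y'$, and
$B_\alpha\cap\X'$ has codimension at least $q+1$ in $\X'$. Hence
$\HH^l_{B_\alpha}(\Y',\X')=0$ for $l\leq2q+2$. Together with (\ref{thom}),
this gives $\HH^l_{\Y_\alpha}(\Y',\X')=0$ in the same range. Therefore
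\begin{equation}\label{inj}
\HH^l(\Y_T,\X_T)\to\HH^l(\Y_{T_0},\X_{T_0})
\quad\text{is injective for }l\leq2q+2.
\end{equation}

\subsection{Construction of the cycles}\label{cycles}
Write $\Y$, $\X$, $B$ for the objects over $T_0$, and let $Z=B\cap\X$. By
$(*)$, $B$ has codimension at least $q+1$ in $\Y$ and $Z$ has codimension at
least $q$ in $\X$. Let $Z_1,\dots,Z_h$ be the closures in $\X_T$ of the
components of $Z$ of codimension $q$. They dominate $T$, because the fibres
of $B$ have dimension at most $m$.

Since $\HH^l_B(\Y)=0$ for $l\leq2q+1$, the isomorphism (\ref{iso}) gives
$$\bigoplus_i\QQ[Z_i]=\HH^{2q}_Z(\X)\simeq\HH^{2q+1}_B(\Y,\X)
\simeq\HH^{2q+1}(\Y,\X).$$
This map factors through $\HH^{2q}(\X_T)_v\subset\HH^{2q+1}(\Y_T,\X_T)$.
The first assertion of the theorem now follows from (\ref{inj}).

\subsection{The degree}
Assume $c\leq b\,d^m/m!$ and $h\geq1$. Let $V_t$ be the general fibre of
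$\bigcup Z_i$ and let $\delta$ be its degree. By (\ref{hilb}),
$$\min(\delta,e/2)\,\frac{(e/2)^m}{m!}\leq h_{V_t}(e)\leq Cb\,\frac{d^m}{m!}.$$
So for large $d$ the degree $\delta$ is bounded independently of $d$ and of
the family. The $V_t$ are then points of a Chow variety of $Y$ whose
dimension is at most a constant $c_0$. The general fibre of the rational
map $t\mapsto V_t$ has codimension at most $c_0$ in $T$, and $\phi$ sends
it into the linear system of hypersurfaces containing $V_t$. Hence
$h_{V_t}(d)\leq c+c_0$. By (\ref{hilb}) again,
$\delta(d-\delta)^m\leq b\,d^m+m!\,c_0$. This forces $\delta\leq b$ for
large $d$.\cucu

\section{Proof of Theorem~\ref{odd}}

Let $E$ be a closed subset of codimension at least $q$ in a smooth variety
$M$. Let $E^\circ$ be the codimension $q$ part of its smooth locus. There is
an exact sequence
\begin{equation}\label{abel}
0\to\HH^{2q+1}_E(M)\to\HH^1(E^\circ)(-q)\to
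\HH^{2q+2}_{E\setminus E^\circ}(M).
\end{equation}
Its last term is the space of codimension $q+1$ cycles supported on
$E\setminus E^\circ$, and has type $(q+1,q+1)$. It follows that
$W_{2q+1}\HH^{2q+1}_E(M)=\HH^1(\widetilde E)(-q)$, where $\widetilde E$ is a
smooth projective model of $E^\circ$, and that the quotient has type
$(q+1,q+1)$.

By Abel's theorem (see \cite[\S5]{Ja}), the Hodge classes of
$\HH^1(E^\circ)$ are spanned by the classes of the forms
$\partial g/(2\pi ig)$ with $g$ a unit. The last map of (\ref{abel}) sends
such a class to $\dv g$. So the Hodge classes of $\HH^{2q+1}_E(M)$ are the
regulators of the higher cycles $\sum(E_j,g_j)$, where the $E_j$ are
components of $E$ of codimension $q$, $g_j\in\C(E_j)^*\otimes\QQ$ and
$\sum\dv g_j=0$ on $M$.

\subsection{The weight filtration}
Keep the notation of section~\ref{cycles}. As $2q+2\leq2N$, the isomorphism
(\ref{iso}) gives an exact sequence
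$$0\to\HH^{2q+1}_Z(\X)\to\HH^{2q+2}(\Y,\X)\to\HH^{2q+2}_B(\Y).$$
Its last term has type $(q+1,q+1)$. By (\ref{abel}) for $E=Z$, the Gysin
maps identify $\bigoplus\HH^1(\widetilde Z_i)(-q)$ with
$W_{2q+1}\HH^{2q+2}(\Y,\X)$, and the quotient has type $(q+1,q+1)$. These
Gysin maps factor through $\HH^{2q+1}(\X_T)_v$, which is a substructure of
$\HH^{2q+2}(\Y,\X)$ by (\ref{inj}). This proves (i).\cucu

\subsection{Construction of the higher cycles}
Let $Y=\PP^{N+1}$ and let $\lambda\in\HH^{2q+1}(\X_T)_v$ be a Hodge class.
By (\ref{iso}) its restriction over $T_0$ is a Hodge class in
$\HH^{2q+2}_B(\Y,\X)$. Its image in $\HH^{2q+2}_B(\Y)$ is a cycle $z$ of
codimension $q+1$ supported on $B$. The class of $z$ in $\HH^{2q+2}(\Y)$ is
zero because $\lambda$ is a vanishing class. So over $K=\C(T)$, the
$m$-cycle $z_K$ of $\PP^{N+1}_K$ has degree zero.

I claim that $z_K=\sum\dv g_j$, where the $g_j$ are rational functions
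(with rational exponents) on subvarieties of dimension $m+1$ \emph{not
contained in} the generic fibre $X_K$. Project $z_K$ from a $K$-point
outside $X_K$ and outside the support of $z_K$ to a general hyperplane. The
cycle is rationally equivalent to its projection on the projecting cone,
and no component of that cone lies in $X_K$. Repeat this inside the
hyperplane, until the cycle lies in a linear space $\PP^{m+1}_K$ not
contained in $X_K$. There it is a divisor of degree zero, hence principal.
This proves the claim.

Shrink $T_0$ so that $z=\sum\dv g_j$ holds on $\Y$. Let $B'$ be the union of
$B$ and of the varieties carrying the $g_j$, and let $Z'=B'\cap\X$. Both
$B'\subset\Y$ and $Z'\subset\X$ have codimension at least $q$. By
(\ref{abel}), the $g_j$ define a Hodge class
$\gamma\in\HH^{2q+1}_{B'\setminus B}(\Y\setminus B)$ with boundary $z$.

Let $G$ be the cohomology in degree $2q+1$ of the cone of
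$R\Gamma_B(\Y)\to R\Gamma_{Z'}(\X)$. It is the relative cohomology of the
square of varieties $\X\setminus Z'$, $\X$, $\Y\setminus B$, $\Y$, so it
carries a functorial mixed Hodge structure. The natural map
$\HH^{2q+2}_B(\Y,\X)\to\HH^{2q+2}_{B'}(\Y,\X)$ factors through $G$, and
there are exact sequences
\begin{gather*}
0\to\HH^{2q+1}_{Z'}(\X)\to G\to\HH^{2q+2}_B(\Y),\\
\HH^{2q+1}_{B'\setminus B}(\Y\setminus B)\to G\to\HH^{2q+2}_{B'}(\Y,\X).
\end{gather*}
For a suitable sign of $\gamma$, the images of $\lambda$ and $\gamma$ in $G$
both map to $z$. By the first sequence, their difference is a Hodge class
$\lambda'\in\HH^{2q+1}_{Z'}(\X)$. By the second one, $\lambda'$ and
$\lambda$ have the same image in $\HH^{2q+2}(\Y,\X)$. By (\ref{abel}) for
$E=Z'$, the class $\lambda'$ is the regulator of a higher cycle supported on
$Z'$. This proves (ii).\cucu

\subsection{The counterexample}
Since $2m\leq N$, the general hypersurface of large degree containing $V$
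is smooth \cite{KA}. The family $T$ has codimension
$c=h_V(d)\sim(\deg V)\,d^m/m!$.

For large $d$ the variety $V$ is cut out by equations of degree $e$. So
Theorem~\ref{main} holds for $A\cup B$ with $A=V\times T_0$, and the fibres
of $A\cup B$ still have dimension at most $m$. These are the only properties
of $B$ used in the proof of (i). Repeating that proof with $A\cup B$ gives
an injection
$$\HH^1(V)(-q)\hookrightarrow W_{2q+1}\HH^{2q+1}(\X_T)_v.$$

Regulators of elements of $\CH^{q+1}(\X_T,1)$ are, up to a power of
$2\pi i$, Hodge classes of type $(q+1,q+1)$. Their complex span is stable
under conjugation and meets $W_{2q+1}$ only in zero. It therefore contains
no nonzero class coming from $\HH^{1,0}(V)$, although these classes lie in
$F^{q+1}\HH^{2q+1}(\X_T)_v$. This proves (iii).\cucu

\end{document}
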